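# Exponential sensitivity and exponential mixing for typical conservative diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** A diffeomorphism is *exponentially sensitive* if every ball of radius $\rho$ reaches a definite size within $O(|\log\rho|)$ iterates. We prove that almost every $C^\infty$ volume-preserving diffeomorphism of a closed manifold is exponentially sensitive if and only if the volume has finitely many ergodic components, each exponentially mixing up to a period. The same holds for symplectic diffeomorphisms. The dimension is arbitrary, and no invariant splitting is assumed. Exponential mixing of all orders and the central limit theorem also follow.

## 1. Exponential Sensitivity and Main Results

### 1.1. Introduction

Deterministic chaos is usually described by two properties: small errors in the initial condition grow exponentially fast, and measurements taken at distant times decorrelate exponentially fast. Proofs of the second property normally require much more than the first, such as a hyperbolic splitting, or a tower or Markov coding with exponential tails [Y, BCS].

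Buzzi, Crovisier and Sarig [BCS] showed that such codings always exist for the measures of maximal entropy of $C^\infty$ surface diffeomorphisms with positive entropy. They expect their mixing theorem to fail for SRB measures unless a hypothesis is added. We identify that hypothesis for the volume of a typical conservative system, in every dimension. It is just the first property above.

**Theorem 1.1.** *Let $M$ be a closed manifold with a smooth probability volume $m$. For almost every $C^\infty$ diffeomorphism $f$ preserving $m$, the following are equivalent:*

*(a) every ball of small radius $\rho$ reaches a definite diameter within $O(|\log\rho|)$ iterates;*

*(b) $m$ has finitely many ergodic components, and each is exponentially mixing, up to a period, for Hölder observables.*

*The same is true of almost every symplectic diffeomorphism.*

The terms are defined below. The implication (b)⇒(a) is elementary and holds for every $f$. The subject of this paper is the converse.

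**Standing Assumptions and Notation.** $M$ is a closed Riemannian manifold of dimension $d\ge2$. The group $\mathcal G$ consists either of all $C^\infty$ diffeomorphisms preserving $m$, or of all those preserving a symplectic form with normalized volume $m$. For $f\in\mathcal G$ put
$$B_n(x,\varepsilon)=\{y:\operatorname{dist}(f^ix,f^iy)\le\varepsilon\text{ for }0\le i\le n\},$$
$$\operatorname{Exp}(\chi,n)=\Big\{x:\max_{0\le i\le n}\|Df^i(x)\|\ge e^{\chi n}\Big\}.$$
We write $\|\cdot\|_\alpha$ for the $\alpha$-Hölder norm. The unadorned norm of a function is its $L^2(m)$ norm.

A property holds for *almost every* $f\in\mathcal G$ if there is a compactly supported probability $\mathbb P$ on $\mathcal G$ such that, for **every** $f_0\in\mathcal G$, it holds for $f_0\circ h$ for $\mathbb P$-a.e. $h$. This is prevalence [HSY], written for a group.

### 1.2. Exponential Sensitivity

**Definition 1.2.** $f$ is *exponentially sensitive* if there are $\varepsilon,C>0$ such that every ball $B$ of radius $\rho\le\frac12$ satisfies $\operatorname{diam}f^i(B)\ge\varepsilon$ for some $0\le i\le C|\log\rho|$.

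**Definition 1.3.** $f$ is *essentially exponentially mixing* if it permutes the atoms of a finite partition of $M$ (mod 0) with the following property. For each $0<\alpha\le1$ there are $C,c>0$ such that, for every atom $A$ and every $n\ge0$,
$$\Big|\int_A\varphi\cdot\psi\circ f^n\,dm-\frac1{m(A)}\int_A\varphi\,dm\int_{f^nA}\psi\,dm\Big|\le Ce^{-cn}\|\varphi\|_\alpha\|\psi\|_\alpha .\tag{1.1}$$

These are conditions (a) and (b). The first has several useful forms.

**Theorem A.** *For every $f\in\mathcal G$, the following are equivalent.*

*(I) $f$ is exponentially sensitive.*

*(II) For some $\chi>0$, $\operatorname{Exp}(\chi,n)=M$ for all large $n$.*

*(III) For some $\chi>0$, $m(M\setminus\operatorname{Exp}(\chi,n))$ decays exponentially.*

*(IV) For some $\varepsilon>0$, $\sup_x m(B_n(x,\varepsilon))$ decays exponentially.*

*(V) For some $\varepsilon>0$, $\int m(B_n(x,\varepsilon))\,dm(x)$ decays exponentially.*

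*They all hold if $f$ is essentially exponentially mixing.*

Condition (V) says that the volume has positive *correlation entropy*, that is, Rényi entropy of order two. In Theorem 1.1 this quantity thus plays the role that topological entropy plays in [BCS].

Every $f\in\mathcal G$ with a dominated splitting satisfies (II). Indeed, the condition number of $Df^n(x)$ then grows exponentially, and it is $O(\|Df^n(x)\|^d)$. In particular, the product of an Anosov map with the identity is exponentially sensitive. It has uncountably many ergodic components, so "almost every" cannot be replaced by "every".

### 1.3. Properties of Typical Sensitive Diffeomorphisms

**Theorem B (Exponential Mixing).** *Every neighborhood of the identity in $\mathcal G$ carries a compactly supported probability $\mathbb P$ with the following property. For every $f_0\in\mathcal G$ and $\mathbb P$-a.e. $h$, if $f=f_0\circ h$ is exponentially sensitive, then it is essentially exponentially mixing.*

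Theorems A and B give Theorem 1.1.

**Theorem C (Multiple Mixing and Central Limit Theorem).** *In Theorem B, the following also holds for $\mathbb P$-a.e. $h$ such that $f$ is exponentially sensitive. Let $A$ be an atom of period $r$, and let $m_A$ be the normalized volume on $A$. Then $(f^r,m_A)$ is exponentially mixing of all orders for Lipschitz observables, and these satisfy the central limit theorem, possibly with zero variance.*

**Remark 1.4.** Three questions remain open here. We do not show that the finite partition is almost surely trivial. We do not treat dissipative maps. Finally, we do not decide whether sensitivity can have positive probability in the absence of a dominated splitting. The main test case is a small perturbation of the standard map with large parameter, where the unperturbed map has positive metric entropy by [OA]. Theorem B reduces essential exponential mixing of almost every such perturbation to the derivative bound (II).

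### 1.4. Historical Context

For interval maps, exponential mixing has been characterized by exponential shrinking of preimages and related conditions [NS, RL]; see [PRS] for the analogous conditions for rational maps. Luzzatto conjectured that slow mixing of non-uniformly expanding maps is always caused by orbits with zero exponent [Lu]. Theorem 1.1 is a statement of this kind for invertible conservative maps. Its easy direction follows an argument of Dolgopyat, Kanigowski and Rodriguez Hertz [DKR, §3].

The strong positive recurrence property of [BCS] has been extended to further potentials on surfaces [LY], and to higher dimensions under an entropy gap condition [BLT].

For the volume and for SRB measures, the closest results assume partial hyperbolicity. Carrasco, Obata, Saghin and Yang obtain finitely many exponentially mixing SRB measures when the center is two-dimensional, bunched, expanding on average and satisfies an exponent gap condition [COSY]. Tsujii and Zhang prove exponential mixing near time-one maps of generic conservative three-dimensional Anosov flows [TZ]. The Pugh–Shub program concerns ergodicity without a rate; see [BW], and [X] for recent progress. For independent random compositions, DeWitt and Dolgopyat derive an essential spectral gap from coexpansion on average [DD]. Our perturbation, by contrast, is drawn once and then iterated.

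Several ideas in the proof come from elsewhere:

- Tsujii used random perturbations to obtain statistical properties of generic maps [T].
- Kaloshin and Hunt introduced interpolation along recurrent orbits [KH].
- Lemma 4.1 combines Yomdin's theorem with a data compression count, as in [OW].
- Section 6 uses an operator renewal equation, as in [S].

### 1.5. Guide to the Paper

Part I proves Theorem A. Part II constructs $\mathbb P$ from independent perturbations in small balls. An orbit that visits such a ball only once experiences that perturbation as fresh noise. We show in §4 that sensitivity makes repeated visits exponentially unlikely. We deduce in §5 that an exponentially small random jump in the middle of a long orbit hardly affects the joint law of its endpoints. Part III derives Theorems B and C from this estimate.

# Part I. Sensitive Diffeomorphisms

## 2. Other Formulations of Sensitivity

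### 2.1. Local Volume Growth

We use Yomdin's theorem in the following form [Yo, G]. The uniformity holds because the constants in the reparametrization lemma depend only on bounds for finitely many derivatives.

**Theorem 2.1 (Yomdin).** *Let $\mathcal K$ be a compact set of $C^\infty$ diffeomorphisms and $\mathcal C$ a compact set of $C^\infty$ curves $[0,1]\to M$. For every $\eta>0$ there are $\varepsilon,C>0$ such that*
$$\int_{\gamma^{-1}B_n(x,\varepsilon)}|(f^n\circ\gamma)'|\le Ce^{\eta n}\qquad(f\in\mathcal K,\ \gamma\in\mathcal C,\ x\in M,\ n\ge0).$$

Integrating over coordinate segments gives $\int_{B_n(x,\varepsilon)}\|Df^n\|\,dm\le C'e^{\eta n}$. Since $B_n\subset B_i$ for $i\le n$, Markov's inequality yields
$$m\big(B_n(x,\varepsilon)\cap\operatorname{Exp}(\chi,n)\big)\le C'(n+1)e^{(\eta-\chi)n}.\tag{2.1}$$

### 2.2. Proof of Theorem A

(II)⇒(III) and (IV)⇒(V) are clear, and (II)⇒(IV) follows from (2.1). For (V)⇒(IV), use $m(B_n(x,\varepsilon/2))^2\le\int m(B_n(y,\varepsilon))\,dm(y)$. For (IV)⇒(I), note that a ball whose first $n$ iterates have diameter less than $\varepsilon$ lies in some $B_n(x,\varepsilon)$, and compare volumes.

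Suppose (II) fails. For every $\chi>0$ there are arbitrarily large $n$ and points $x\notin\operatorname{Exp}(\chi,n)$. Volume preservation gives
$$\|Df^{l-i}(f^ix)\|\le H:=Ce^{d\chi n}\qquad(0\le i\le l\le n).$$
Put $\eta=1/(nH)$. If the orbit of $y$ stays $\eta$-close to that of $x$ before time $l\le n$, expanding the product of the perturbed derivatives gives
$$\|Df^l(y)\|\le CH(1+C\eta H)^l\le C'H.$$
By induction on $l$, this applies to all $y$ in the ball of radius $\eta/(C'H)$ about $x$. For large $n$, this radius exceeds $e^{-3d\chi n}$. Up to time $n$, the iterates of the ball have diameter at most $2\eta$, and the derivatives on it are less than $e^{2d\chi n}$. Since $\chi$ is arbitrary, both (I) and (III) fail.

Finally, assume (1.1). Choose $\varepsilon$ so that balls of radius $2\varepsilon$ have less than half the volume of each atom. Suppose $B=B(x,\rho)$ and $\operatorname{diam}f^nB<\varepsilon$. Take
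$$\varphi=(\rho-\operatorname{dist}(\cdot,x))_+,\qquad\psi=\operatorname{dist}(\cdot,f^nB).$$
Then $\varphi\cdot\psi\circ f^n=0$, while $\psi$ has mean at least $\varepsilon/2$ on each atom. Summing (1.1) over the atoms gives $\rho^{d+1}\le Ce^{-cn}$, which proves (I). ∎

# Part II. Random Perturbations

## 3. Construction of the Measure

### 3.1. Blocks

Fix a finite atlas in which $m$ is a constant multiple of Lebesgue measure, using Darboux charts in the symplectic case. Let $j_0$ be large. For $j\ge j_0$ put $r_j=2^{-j}$ and $\sigma_j=e^{-j^2}$.

A *block* $b$ of *level* $j$ consists of a center $c_b$, taken from a fixed maximal $r_j$-separated subset of $M$, and an orthonormal basis $(e_i)$, taken from a fixed maximal $1/j$-separated subset of $O(d)$. There are $e^{O(j)}$ blocks of level $j$. Attach to each center a chart containing a ball of fixed radius about it, translated so that the center is the origin. Put
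$$I_b=B(c_b,3r_j),\qquad V_b=B(c_b,6r_j).$$
Let $\ell_i=\langle e_{i+1},\cdot\rangle$, with indices modulo $d$. In the symplectic case let $\ell_i=\langle Je_i,\cdot\rangle$ instead, where $J$ is the standard complex structure. In both cases $\ell_i(e_i)=0$.

The *parameter* $\omega_b$ is a list of polynomials $P_1,\dots,P_d$ of degree at most $j$, with coefficients in $[-2,2]$. It defines the shears
$$S_i(z)=z+\sigma_jP_i(\ell_i(z))\,e_i.$$
To localize them, take a cutoff $\phi_b$ equal to one on $B(c_b,4r_j)$ and supported in $B(c_b,5r_j)$, with $C^s$ norm $O_s(r_j^{-s})$. Set $\mathcal H_i=\sigma_j\phi_b\int_0^{\ell_i}P_i$, and consider the divergence-free field
$$(\partial_{e_{i+1}}\mathcal H_i)e_i-(\partial_{e_i}\mathcal H_i)e_{i+1},$$
or the Hamiltonian field $-J\nabla\mathcal H_i$ in the symplectic case. Its time-one map equals $S_i$ near $I_b$. Let $g_b\in\mathcal G$ be the composition of these $d$ maps, with $i=1$ acting first.

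List the blocks $b_1,b_2,\dots$ by nondecreasing level. For each $s$, the $C^s$ norms of all these fields are summable, uniformly in the parameters. Hence
$$h_\omega=\lim_{l\to\infty}g_{b_1}\circ\cdots\circ g_{b_l}$$
exists in $\mathcal G$ and is continuous in $\omega=(\omega_b)$. It lies in any prescribed neighborhood of the identity if $j_0$ is large.

Let all coefficients be independent, with density $(1-|x|)_+$. We denote the law of $\omega$, and that of $h_\omega$, by $\mathbb P$.

Fix $f_0$ and write $f=f_\omega=f_0\circ h_\omega$. Let $\mathcal K$ be the compact set of all $f_\omega$ with coefficients in $[-2,2]$. For a block $b$ of level $j$, we have the following.

**(P1)** On a neighborhood of $M\setminus V_b$, the map $f$ does not depend on $\omega_b$.

**(P2)** On $I_b$, $f=F^+\circ S_d\circ\cdots\circ S_1\circ F^-$. The maps $F^\pm\in\mathcal G$ are independent of $\omega_b$ and uniformly bounded in $C^2$. Both $F^-$ and the $S_i$ are $e^{-j^2/2}$-close to the identity in $C^1$.

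**(P3)** Let $v\in[-2,2]^d$ be the vector of constant terms of the $P_i$. Freeze all other coefficients and write $f=f_v$. For $x\in I_b$ and $z=F^-(x)$,
$$f_v(x)=F^+\big(z+\sigma_j\Gamma(z,v)\big).$$
Here $\Gamma$ is uniformly bounded in $C^2$, and $\partial_v\Gamma$ is within $1/10$ of a constant orthogonal matrix. In particular, $v\mapsto f_v(x)$ is an embedding with Jacobian comparable to $\sigma_j^d$.

### 3.2. An Interpolation Lemma

An orbit evaluates the $P_i$ at points that depend on the values found earlier. The next lemma shows that this dependence introduces no Jacobian.

**Lemma 3.1.** *Let $\mathcal P$ be a Euclidean space. For $1\le\nu\le K$, let $\lambda_\nu(y)$ be a linear form on $\mathcal P$ that is a Borel function of $y_1,\dots,y_{\nu-1}$. For $\zeta\in\mathbb R^K$, define $y^\zeta(P)$ recursively by $y_\nu=\lambda_\nu(y)(P)+\zeta_\nu$.*

*Let $Y\subset\mathbb R^K$ be a Borel set on which these forms are linearly independent. Let $Q:Y\to\mathcal P$ be Borel, with $\lambda_\nu(y)(Q(y))=\zeta_\nu$ for all $\nu$. Then*
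$$P\longmapsto P-Q(y^0(P))$$
*is a bijection from $\{y^0\in Y\}$ to $\{y^\zeta\in Y\}$ that preserves Lebesgue measure.*

*Proof.* Once $y_1,\dots,y_{\nu-1}$ are prescribed, $P$ ranges over an affine subspace on which $\lambda_\nu$ is a fixed form. Applying Fubini's theorem $K$ times, we find that Lebesgue measure on $\{y^\zeta\in Y\}$ equals
$$\int_Y\operatorname{Leb}_{\{y^\zeta=y\}}\ \frac{dy}{\|\lambda_1(y)\wedge\dots\wedge\lambda_K(y)\|}.$$
The denominator does not involve $\zeta$. The affine subspace $\{y^\zeta=y\}$ is the translate of $\{y^0=y\}$ by $-Q(y)$. ∎

## 4. Repetitions Along Orbits

### 4.1. Chains

Fix $\chi>0$ and $a>0$. Let $n$ be large, and let $n/2\le p<N\le2n^{3/2}$. The threshold for $n$ may depend on all fixed constants, but **the constants $\theta,k,\beta$ below do not depend on $a$.** Put
$$\delta=\exp(-n^{1/10}),\qquad\delta'=\exp(-n^{1/3}).$$

A *jump* is a random map $\xi:M\to M$ that moves points by at most $e^{-an}$, and for which the average of $\xi_*m$ is $m$. The identity is an example. A *chain* is a sequence $x_0,\dots,x_N$ with $x_{t+1}=f(x_t)$, except that $x_p=\xi(f(x_{p-1}))$. The *stationary chain on $(t,w]$* follows the same rule, but starts at time $t+1$ from an independent point with law $m$. Each of its points has law $m$.

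For $-1\le t<w$, call $(t,w]$ *expanding* if it contains an interval $[t',t'+T']$ such that
$$T'\ge(w-t)/4,\qquad p\notin(t',t'+T'],\qquad x_{t'}\in\operatorname{Exp}(\chi,T').$$
The chain is *admissible up to time $u$* if every $(t,w]$ with $w\le u$ and $w-t\ge n^{1/4}$ is expanding.

Given a finite set $S$, a time $t$ is *new* if $x_t$ is more than $\delta$ away from $S$ and from all earlier points of the chain.

**Lemma 4.1.** *There is $\theta>0$ with the following property. Let $f\in\mathcal K$, $\#S\le n^2$ and $T=w-t\ge n^{1/4}$. For the stationary chain, the probability that $(t,w]$ is expanding and has at most $\theta T$ new times is at most $e^{-\chi T/5}$.*

*Proof.* Take $\varepsilon$ from (2.1) with $\eta=\chi/10$. Partition $M$ into $K_0$ sets of diameter at most $\varepsilon/2$. Choose an integer $l\asymp n^{1/10}$ such that two $\delta$-pseudo-orbits starting within $\delta$ stay within $\sqrt\delta$ for $l$ steps.

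Encode the chain from left to right. At a new time, record the partition element and advance one step. At any other time, record a point of $S$, or an earlier time, which shows that it is not new, and advance $l$ steps. If there are at most $\theta T$ new times, the number of codes is at most
$$(T+1)^2(2K_0)^{\theta T}(4n^2)^{T/l+1}\le e^{\chi T/50}$$
for small $\theta$ and large $n$.

Two chains with the same code stay within $\varepsilon/2+2T\sqrt\delta\le\varepsilon$ of each other, by induction on time. Thus, given the code and $[t',t'+T']$, the point $x_{t'}$ lies in a fixed set $B_{T'}(x,\varepsilon)\cap\operatorname{Exp}(\chi,T')$. By (2.1), the total probability is at most $CT^3e^{\chi T/50-9\chi T/40}\le e^{-\chi T/5}$. ∎

### 4.2. Critical Intervals

Now let $\omega$, $x_0$, $\xi$ and an auxiliary variable $\upsilon$ be independent, with joint law $\mathbf P$.

A *background* is a list $Z=Z(\omega,\upsilon)$ of at most $2N+2$ points which is *local*: for every block $b$, if $Z$ avoids $V_b$, then changing $\omega_b$ leaves $Z$ unchanged. By (P1), forward and backward orbit segments of given points are local. New times are henceforth defined relative to the local set
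$$S=\bigcup_{0\le i\le l_0}f^i(Z),\qquad l_0=\lceil2n^{1/4}\rceil.$$
Let $\mathcal F_t$ be generated by $S$, the points $x_0,\dots,x_t$, and the derivatives $Df(x_u)$ for $u<t$.

Put $k=\lceil2/\theta\rceil$. An interval $[t,w]$ with $T=w-t\ge n^{1/4}$ is *critical* if:

- $t$ is new;
- $(t,w]$ is expanding and contains at most $\theta T$ new times;
- the chain visits $B(x_t,\delta/2)$ at most $k$ times during $[t,w]$.

This event belongs to $\mathcal F_w$.

**Lemma 4.2.** *There is $\beta>0$ such that $\mathbf P([t,w]\text{ is critical}\mid\mathcal F_t)\le e^{-\beta(w-t)}$.*

*Proof.* **Step 1: choice of a block.** Let $j_1$ be least with $7r_{j_1}\le\delta/2$. Call a block $b$ of level $j\in[j_1,j_1+3k]$ a *candidate* if $\operatorname{dist}(x_t,c_b)\le r_j$ and $S,x_0,\dots,x_{t-1}$ avoid $V_b$. There are at most $n^{O(1)}$ candidates. Each satisfies $V_b\subset B(x_t,\delta/2)$ and $\sigma_j^{-1}=e^{O(n^{1/5})}$.

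If $[t,w]$ is critical, some candidate has the following property, with $c_k>0$ a constant.

**(A)** Whenever $t<u\le w$ and $x_u\in V_b$, we have $x_u\in I_b$ and $|\ell_i(x_u)-\ell_i(x_t)|\ge c_k\operatorname{dist}(x_u,x_t)$ for all $i$.

Indeed, the annuli $\{r_j\le\operatorname{dist}(\cdot,x_t)<7r_j\}$ for $j=j_1,j_1+3,\dots,j_1+3k$ are disjoint, so one of them is not visited. Use this level and a center within $r_j$ of $x_t$. For a Haar-random basis, each $\ell_i$ is a uniformly distributed unit form. So some basis satisfies the at most $dk$ inequalities in (A) with $2c_k$ in place of $c_k$, if $c_k$ is small. A nearby basis from the net then satisfies (A).

Fix $b$. By locality, the event that $b$ is a candidate does not depend on $\omega_b$, and on this event neither do the variables generating $\mathcal F_t$. If $t<p$, none of these depends on $\xi$ either. We may therefore freeze everything except $\omega_b$ and, when $t<p$, the jump $\xi$. Write $\operatorname{Prob}$ for the remaining probability.

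**Step 2: resampling.** Let $t<w'\le w$ and $\Delta\ge0$. Let $\mathcal T$ be a Borel condition on the points $x_u$ for $t<u\le w'$ and the derivatives $Df(x_u)$ for $t<u<w'$. Let $\mathcal E$ be the event that $\mathcal T$ holds and the chain visits $V_b$ fewer than $k$ times during $(t,w')$, each time as in (A) and at distance at least $e^{-\Delta}$ from $x_t$. We claim that
$$\operatorname{Prob}(\mathcal E)\le e^{2dk\Delta+O(n^{1/5})}\,\pi(\mathcal T),\tag{4.1}$$
where $\pi(\mathcal T)$ is the supremum, over $f\in\mathcal K$, of the probability of $\mathcal T$ for the stationary chain.

Fix $\xi$ for the moment. At time $t$, and at each later visit $u<w'$, the chain evaluates $P_1,\dots,P_d$ at successive nodes $s_{u,1},\dots,s_{u,d}$. By (P2) and (A), $|s_{u,i}-s_{t,i}|\ge c_ke^{-\Delta}/2$ for $u>t$. Hence the polynomials
$$Q_i(X)=\prod_{\text{visits }u>t}\Big(\frac{X-s_{u,i}}{s_{t,i}-s_{u,i}}\Big)^2$$
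have degree at most $2k\le j$ and coefficients $O(e^{2k\Delta})$. Let $\eta=c\,e^{-2k\Delta}$ with $c$ small. For $\zeta\in[-\eta,\eta]^d$, consider
$$(P_i)\longmapsto(\widetilde P_i)=(P_i-\zeta_iQ_i).\tag{4.2}$$
This sends coefficients in $[-1,1]$ to coefficients in $[-\frac32,\frac32]$.

Run the chain with the polynomials $\widetilde P_i+\zeta_i$ at time $t$, and with $\widetilde P_i$ afterwards. We have $Q_i(s_{t,i})=1$, and $Q_i$ has a double zero at each later node. So this chain has the same points as the original up to time $w'$, and the same derivatives during $(t,w')$. It therefore satisfies $\mathcal T$.

Split $\mathcal E$ into boundedly many pieces, according to the number of visits and to which later nodes coincide. On each piece, list the evaluations in chronological order, omitting repeated ones. Each node can be computed from the preceding values by following the chain; extend this rule arbitrarily where it is undefined. The evaluation forms are independent, because each polynomial is evaluated at no more than $k$ distinct nodes. Lemma 3.1, with shift $(\zeta,0,\dots,0)$, shows that (4.2) is injective and preserves Lebesgue measure on each piece.

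The density of $\omega_b$ is at most one. Thus the probability of $\mathcal E$ is at most a constant times the volume of the set of $\widetilde P\in[-\frac32,\frac32]^{d(j+1)}$ whose modified chain satisfies $\mathcal T$.

Now average over $\zeta$ with $\widetilde P$ fixed. By (P3), the image of $x_t$ under the modified step has density at most $C(\eta\sigma_j)^{-d}$. The subsequent steps use one fixed map of $\mathcal K$. If $t<p$, average over $\xi$ as well; otherwise these steps do not involve $\xi$. We obtain
$$\operatorname{Prob}(\mathcal E)\le C\,3^{d(j+1)}(\eta\sigma_j)^{-d}\pi(\mathcal T),$$
which is (4.1).

**Step 3: conclusion.** Put $\beta_i=(4k)^i\beta$, with $\beta$ so small that $2dk\beta_k\le\chi/10$. On a critical interval, let $u_1<u_2<\cdots$ be the returns to $B(x_t,\delta/2)$. There are fewer than $k$ of them.

Suppose first that $\operatorname{dist}(x_{u_i},x_t)\ge e^{-\beta_iT}$ for all $i$. Use (4.1) with $w'=w$, with $\Delta=\beta_kT$, and with the event of Lemma 4.1 for the set $S\cup\{x_0,\dots,x_t\}$. The bound is $e^{-\chi T/10+o(T)}$.

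Otherwise, let $i$ be the first index for which this inequality fails. For each possible value $w'$ of $u_i$, use (4.1) with $\Delta=\beta_{i-1}T$ and the condition $x_{w'}\in B(x_t,e^{-\beta_iT})$. By invariance of the volume, $\pi(\mathcal T)\le Ce^{-d\beta_iT}$. The bound is $e^{-d\beta_iT/2+o(T)}$.

Both bounds are at most $e^{-4\beta T+o(T)}$. Summing over $i$, $w'$ and the candidates proves the lemma. ∎

### 4.3. Exponential Tails for Repetitions

Call a time $t$ a *repeat* if $x_t$ is within $2\delta'$ of $Z\cup\{x_0,\dots,x_{t-1}\}$.

**Proposition 4.3.** *Suppose $x_0$ has density at most $L$. Let $p\le u\le N$ and $R\ge\sqrt n$. The probability that the chain is admissible up to time $u$ and has at least $R$ repeats in $[p,u]$ is at most*
$$2e^{-\beta R/14}+Le^{-\chi n/20}.$$

*Proof.* First discard the event that, for some $w\in[p,u]$, the interval $(-1,w]$ is expanding and has at most $\theta(w+1)$ new times. By Lemma 4.1, applied with $\omega$ and $\upsilon$ fixed, its probability is at most $Le^{-\chi n/20}$.

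Let $t_*\in[p,u-l_0]$ be a repeat, and put $w=t_*+l_0$. Since $C^{l_0}(2\delta'+e^{-an})\le\delta$, no time in $[t_*,w]$ is new. Let $T$ be least such that $(w-T,w]$ contains more than $\theta T$ new times. It exists by the preceding paragraph, and $T>l_0$.

By minimality, more than $\theta T/2$ new times lie in $(w-T,w-\lfloor T/2\rfloor]$. The corresponding balls $B(x_t,\delta/2)$ are disjoint, so one of them receives at most $k$ visits during $(w-T,w]$. For this $t$ we have $n^{1/4}\le w-t<T$. Minimality of $T$ and admissibility show that $[t,w]$ is critical. It contains $t_*$.

Critical intervals therefore cover at least $R/2$ times. By Vitali's covering lemma, some disjoint family of them has total length at least $R/7$. Applying Lemma 4.2 successively, a given disjoint family is critical with probability at most $\prod e^{-\beta(w_i-t_i)}$. The sum over all families of total length at least $R/7$ is at most
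$$e^{-\beta R/14}\prod_{w-t\ge n^{1/4}}\big(1+e^{-\beta(w-t)/2}\big)\le2e^{-\beta R/14}.\qquad∎$$

## 5. Cutting an Orbit

### 5.1. The Estimate

Choose $a>0$ with $16da\le\min(\beta/100,\chi/40)$. From now on $n$ is a power of two.

Repeated regular subdivision of a smooth triangulation gives nested finite partitions $\mathcal Q_n$ whose cells have diameter at most $e^{-an}$ and, for large $n$, volume at least $e^{-2dan}$. Let $E_n$ be conditional expectation with respect to $\mathcal Q_n$, and let $H_n$ be its range. Put $U\varphi=\varphi\circ f^{-1}$.

Let $n/2\le p,q\le n^{3/2}$ and $N=p+q$. A chain of *type 0* has $\xi=\mathrm{id}$. For a chain of *type 1*, $\xi$ sends each cell of $\mathcal Q_n$ to an $m$-distributed random point of that cell.

A *weight* is a Borel function $\Phi$ of $(x_t)_{t\notin[p,p+n/4]}$ with values in $[0,1]$. For fixed $f$, define an operator $\mathcal D_\Phi$ on $H_{4n}$ by
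$$\langle\mathcal D_\Phi\varphi,\psi\rangle=\sum_{\iota=0,1}(-1)^\iota\,\mathrm E\big[\varphi(x_0)\Phi(x^\iota)\overline{\psi(x^\iota_N)}\big].$$
Here $x^\iota$ has type $\iota$, and the average is over $x_0\sim m$ and $\xi$. In particular,
$$\mathcal D_1=E_{4n}U^q(I-E_n)U^pE_{4n}.$$

Fix $n_0$. Let $G$ be the set of $\omega$ such that $\operatorname{Exp}(2\chi,T)=M$ for all $T\ge n_0$.

**Proposition 5.1.** *There is $c>0$ such that $\int_G\|\mathcal D_\Phi\|^2\,d\mathbb P\le e^{-4cn}$ for all large $n$, uniformly in $p,q,\Phi$.*

### 5.2. Proof of Proposition 5.1

Let $\Lambda$ be a large constant bounding the derivatives of the maps in $\mathcal K$. Put $s=\lfloor\tau n\rfloor$, where $0<\tau<1/4$ is so small that $\Lambda^{2s}\le e^{an/3}$. Let $\kappa$ be zero on $(-\infty,1]$, one on $[2,\infty)$, and affine in between.

**Step 1: a second moment.** We replace the condition $\omega\in G$ by a condition along the chain. Put
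$$\Xi(x)=\prod_{[t,t+T]}\kappa\Big(e^{-\chi T}\max_{i\le T}\|Df^i(x_t)\|\Big).$$
The product runs over the intervals with $T\ge n^{1/5}$ that lie in one of $[0,p-1]$, $[p,p+s]$ and $[p+s,N]$. On $G$ we have $\Xi=1$. For any $\omega$, a chain with $\Xi>0$ is admissible up to time $N$.

For $B,B'\in\mathcal Q_{4n}$, let $\pi^\iota(B,B')$ be the mean of $(\Xi\Phi)(x^\iota)1_{B'}(x^\iota_N)$ when $x_0$ is uniform in $B$. Bounding the operator norm by the Hilbert–Schmidt norm gives
$$1_G\|\mathcal D_\Phi\|^2\le\sum_Bm(B)\sum_{B'}\frac{(\pi^0(B,B')-\pi^1(B,B'))^2}{m(B')}.\tag{5.1}$$

Fix $B$. Let $y$ be a second chain of either type, for the same map $f$, with an independent starting point in $B$ and an independent jump. Let $B_y\in\mathcal Q_{4n}$ be the cell containing $y_N$. Set
$$\varrho=1_{B_y}/m(B_y),\qquad Y^\iota=(\Xi\Phi)(y)\,(\Xi\Phi)(x^\iota)\,\varrho(x^\iota_N).$$
Expanding the square in (5.1), it suffices to show that $\mathbf E Y^0-\mathbf EY^1$ is exponentially small. Here $\mathbf E$ also averages over $\omega$.

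Call $t\in(p,N)$ *isolated* if $x_t$ is more than $\delta'$ away from all other points of both chains. Let $j$ satisfy $r_j\le\delta'/10<2r_j$, and select one block for each center of level $j$. The number of these blocks is $e^{o(n)}$, and so is $\sigma_j^{-1}$.

For a selected block $b$ and $t\in(p,p+s)$, let $D_{t,b}$ be the distance from $c_b$ to the points of the two chains other than $x_t$. Define
$$\kappa_{t,b}=\kappa\big(3-\operatorname{dist}(x_t,c_b)/r_j\big)\,\kappa\big(D_{t,b}/r_j-5\big).$$
Order the pairs $(t,b)$, and put
$$W_{t,b}=\kappa_{t,b}\prod_{(t',b')<(t,b)}(1-\kappa_{t',b'}).$$
These functions are $e^{o(n)}$-Lipschitz in the points of the chains. Their sum is at most one, and equals one if $(p,p+s)$ contains an isolated time. If $W_{t,b}\ne0$, then $x_t\in B(c_b,2r_j)$ and all other points avoid $V_b$.

**Step 2: cancellation at an isolated time.** We claim that
$$\big|\mathbf E[W_{t,b}(x^0,y)Y^0]-\mathbf E[W_{t,b}(x^1,y)Y^1]\big|\le e^{-an/2}.\tag{5.2}$$

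Start $x^0$ and $x^1$ at the same point. Fix all variables except the constant terms $v$ of $b$, and let $f_*$ be the map with $v=0$. Define *frozen* chains by using $f_*$ at every step, except that $x^\iota$ uses $f_v$ at time $t$.

Freezing does not change either integrand. Indeed, if $W_{t,b}$ is nonzero for the frozen chains or for the actual ones, then (P1) shows that their points and derivatives agree.

The frozen chain $y$ and the points $z^\iota=x^\iota_t$ do not depend on $v$. During $[p,t]$, the chains $x^0$ and $x^1$ stay within $\epsilon=\Lambda^se^{-an}$ of each other. We may assume that $z^0,z^1\in I_b$, since otherwise both integrands vanish.

In each integral, change variables from $v$ to $\hat x=f_v(z^\iota)$. Let $g^\iota$ be the density of $\hat x$. We use (P3) and the Lipschitz continuity of the density of $v$. Wherever either $g^\iota$ is nonzero, both corresponding parameters $v^0,v^1\in[-2,2]^d$ exist, and
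$$|v^0-v^1|\le C\sigma_j^{-1}\epsilon,\qquad g^\iota\le C\sigma_j^{-d},\qquad|g^0-g^1|\le C\sigma_j^{-d-1}\epsilon.$$

For a common value of $\hat x$, the two chains coincide before time $p$ and after time $t$. So $\Phi$, $\varrho(x_N)$ and the factors of $\Xi$ from $[0,p-1]$ and $[p+s,N]$ agree. The remaining factors of $\Xi$ involve products of at most $s$ derivatives. These factors, and $W_{t,b}$, differ by at most $\Lambda^s\epsilon\,e^{o(n)}$. The difference of the integrals is therefore at most
$$\Lambda^{2s}e^{-an+o(n)}\int\varrho(f_*^{N-t-1}\hat x)\,dm(\hat x).$$
The last integral equals one. This proves (5.2), which we then sum over the $e^{o(n)}$ pairs $(t,b)$.

**Step 3: absence of isolated times.** Let $\mathcal B$ be the event that $x$ is admissible up to time $N$ and has no isolated time in $(p,p+s)$. It remains to bound $\mathbf E[1_{\mathcal B}\varrho(x_N)]$ for each type.

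We use the following observation. Suppose that for $R$ times $t\in(p,u]$, the point $x_t$ is within $\delta'$ of $Z$ or of some $x_{t'}$ with $t'\ne t$ and $t'\le u$. Then there are at least $R/2$ repeats in $[p,u]$. Indeed, each such time that is not a repeat has a later partner, which is a repeat. Two non-repeats cannot share a partner, since their points are more than $2\delta'$ apart.

Suppose first that $(p,N)$ contains no isolated time. With background $Z=y$, there are then at least $n/5$ repeats. By Proposition 4.3, this case contributes at most
$$e^{8dan}\big(2e^{-\beta n/70}+e^{8dan-\chi n/20}\big),$$
which is exponentially small by the choice of $a$.

Otherwise, there are a time $u\in[p+s,N)$ and a selected block $b$ such that $x_u\in I_b$ and all other points avoid $V_b$. Fix $(u,b)$. Freeze the chains as in Step 2, and integrate over the constant terms of $b$. The point $x_{u+1}$ has density at most $C\sigma_j^{-d}$, and hence so does $x_N$.

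The contribution of $(u,b)$ is thus at most $C\sigma_j^{-d}$ times the probability of the following event, in which $x_N$ is chosen uniformly in $B_y$ and $x_{u+1},\dots,x_N$ is its backward orbit:

- $x_0,\dots,x_u$ is admissible;
- no time in $(p,p+s)$ is isolated;
- all points of the two chains other than $x_u$ avoid $V_b$.

By the last condition, we may compute all these points with $f_\omega$ instead of $f_*$. The chain $y$ and the backward orbit together form a background $Z$, determined by $\omega$ and by variables independent of $x_0$ and $\xi$. There are at least $(s-1)/2$ repeats in $[p,u]$. Proposition 4.3, summed over $(u,b)$, bounds the contribution by
$$e^{o(n)}\big(2e^{-\beta(s-1)/28}+e^{8dan-\chi n/20}\big).$$
This is exponentially small as well. ∎

# Part III. Properties of Typical Sensitive Diffeomorphisms

## 6. Proofs of the Consequences

### 6.1. Standing Assumptions

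By Theorem A, the exponentially sensitive maps are covered by countably many sets $G$, with $\chi$ rational and $n_0\in\mathbb N$. Fix one of them. By Proposition 5.1 and the Borel–Cantelli lemma, for almost every $\omega\in G$ there is a power of two $n_1$ such that
$$\|E_{4n}U^q(I-E_n)U^pE_{4n}\|\le e^{-cn}\qquad(n\ge n_1,\ n/2\le p,q\le4n).\tag{6.1}$$
Fix such an $\omega$. Put $\gamma=\min(a,c/8)$, and increase $n_1$ so that $ne^{-cn}\le e^{-4\gamma n}$ for $n\ge n_1$.

Let $\mathcal L$ be the space of functions for which
$$\|\varphi\|_{\mathcal L}=\|\varphi\|+\sup_ne^{\gamma n}\|\varphi-E_n\varphi\|$$
is finite. It contains the Lipschitz functions, and it is closed under products of bounded elements. In §§6.2–6.3, the letters $k,l,n,T$ denote powers of two.

### 6.2. Regularity of Eigenfunctions

**Lemma 6.1.** *Every eigenfunction of $U$ belongs to $\mathcal L$.*

*Proof.* For $T\ge n\ge n_1$, put $b(T)=\|E_TU^T(I-E_n)U^TE_T\|$. By (6.1), $b(n)\le e^{-cn}$.

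In the operator defining $b(2T)$, insert $E_T$ in the middle of each factor $U^{2T}$. Treat the terms $I$ and $E_n$ separately. Each of the four insertions costs at most $e^{-cT}$, by (6.1). Hence $b(2T)\le b(T)+4e^{-cT}$, and $b(T)\le Ce^{-cn}$ for all $T\ge n$.

Test the operator on an eigenfunction $g$ and let $T\to\infty$. Since $E_Tg\to g$, we obtain $\|g-E_ng\|^2\le Ce^{-cn}\|g\|^2$. ∎

### 6.3. Exponential Decay of Correlations (Theorem B)

**A decomposition.** Let $u\in H_{2k}$ with $k\ge n_1$. Put
$$v_k=E_kU^ku,\qquad u_k=(I-E_k)U^ku,$$
and, for $n\ge k$,
$$v_{2n}=E_{2n}U^nu_n,\qquad u_{2n}=(I-E_{2n})U^nu_n.$$
All these vectors have norm at most $\|u\|$. For every $t\ge0$,
$$U^tu=\sum_{k\le l\le t}U^{t-l}v_l+\mathsf r_t(u),\tag{6.2}$$
where $\mathsf r_t(u)=U^tu$ for $t<k$, and $\mathsf r_t(u)=U^{t-n}u_n$ for $k\le n\le t<2n$.

Taking $t=n$ in (6.2) gives
$$u_n=(I-E_n)\Big(U^nu-\sum_{k\le l<n}U^{n-l}v_l\Big).$$
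The exponents here lie in $[n/2,n]$, and $u$ and the $v_l$ lie in $H_{4n}$. So (6.1) implies
$$\|E_{4n}U^qu_n\|\le e^{-4\gamma n}\|u\|\qquad(n/2\le q\le4n).$$
In particular, $\|v_{2n}\|\le e^{-4\gamma n}\|u\|$. For $2n\le t<4n$ we have $\mathsf r_t(u)=U^{t-n}u_n-U^{t-2n}v_{2n}$. Splitting $\psi$ into $E_{4n}\psi$ and the remainder, we obtain
$$\|v_l\|\le e^{-\gamma l}\|u\|\quad(l>k),\qquad|\langle\mathsf r_t(u),\psi\rangle|\le3e^{-\gamma t}\|u\|\|\psi\|_{\mathcal L}\quad(t\ge2k).\tag{6.3}$$

**The renewal equation.** Let $\mathcal X$ be the Banach space of sequences $\mathbf u=(u^{(k)})_{k\ge n_1}$ with $u^{(k)}\in H_{2k}$ and norm $\sum e^{\gamma k/2}\|u^{(k)}\|$.

Define $R_l:\mathcal X\to\mathcal X$ as follows. It sends a vector $u$ in coordinate $k\le l$ to the associated vector $v_l$, placed in coordinate $\max(l/2,n_1)$. It vanishes on coordinates $k>l$.

Each $R_l$ has finite rank, and $\|R_l\|\le Ce^{-\gamma l/4}$. On coordinate $k=l$, this bound comes from the ratio of the weights. On coordinates $k<l$, it comes from (6.3). Thus $R(z)=\sum z^lR_l$ is a holomorphic family of compact operators on the disc $|z|<e^{\gamma/4}$, with $R(0)=0$.

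For $\psi\in\mathcal L$, define functionals on $\mathcal X$ by
$$F_\psi(z)\mathbf u=\sum_{t,k}z^t\langle U^tu^{(k)},\psi\rangle,\qquad G_\psi(z)\mathbf u=\sum_{t,k}z^t\langle\mathsf r_t(u^{(k)}),\psi\rangle.$$
The coefficient of $z^t$ in $G_\psi$ has norm at most $4e^{-\gamma t/4}\|\psi\|_{\mathcal L}$. This follows from the weights when $k>t/2$, and from (6.3) otherwise. So $G_\psi$ is holomorphic on the same disc. For $|z|<1$, equation (6.2) says that
$$F_\psi(z)=F_\psi(z)R(z)+G_\psi(z).$$

Represent $\varphi\in\mathcal L$ by the sequence $\mathbf u_\varphi$ with $u^{(n_1)}=E_{2n_1}\varphi$ and $u^{(k)}=(E_{2k}-E_k)\varphi$ for $k>n_1$. Its coordinates sum to $\varphi$, and its norm is $O(\|\varphi\|_{\mathcal L})$. Hence, near zero,
$$\mathcal C(z):=\sum_{t\ge0}z^t\langle U^t\varphi,\psi\rangle=G_\psi(z)(I-R(z))^{-1}\mathbf u_\varphi.\tag{6.4}$$
By the analytic Fredholm theorem [DZ, Appendix C], $(I-R(z))^{-1}$ is meromorphic on $|z|<e^{\gamma/4}$, with principal parts of finite rank. So (6.4) continues $\mathcal C$ to this disc.

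**The poles on the unit circle.** For $|\lambda|=1$, let $\Pi_\lambda$ be the orthogonal projection onto $\ker(U-\lambda)$. The mean ergodic theorem gives
$$\lim_{r\uparrow1}(1-r)\,\mathcal C(r\bar\lambda)=\langle\Pi_\lambda\varphi,\psi\rangle.$$
The principal part of $\mathcal C$ at $\bar\lambda$ is therefore $\langle\Pi_\lambda\varphi,\psi\rangle/(1-\lambda z)$. By (6.4) and the density of $\mathcal L$ in $L^2$, each $\Pi_\lambda$ has finite rank, and only finitely many are nonzero. Let $\Pi$ be their sum.

Choose $0<c_1<\gamma/4$ such that $(I-R(z))^{-1}$ has no pole in $1<|z|\le e^{c_1}$. Subtract the principal parts from $\mathcal C$ and apply Cauchy's estimate. This gives
$$|\langle U^t(I-\Pi)\varphi,\psi\rangle|\le Ce^{-c_1t}\|\varphi\|_{\mathcal L}\|\psi\|_{\mathcal L}.\tag{6.5}$$

The closed span of the eigenfunctions is the $L^2$ space of an invariant $\sigma$-algebra, the Kronecker factor. Since it has finite dimension, $\Pi$ is conditional expectation with respect to a finite partition permuted by $f$.

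By Lemma 6.1, $1_A\in\mathcal L$ for each atom $A$. Applying (6.5) to $1_A\varphi$ proves (1.1) for Lipschitz functions. For Hölder functions, smooth at scale $e^{-c_1n/4}$ and use the Lipschitz bound. ∎

### 6.4. Multiple Mixing and the Central Limit Theorem (Theorem C)

Fix an order $K$. Consider weights that are products of at most $K$ factors $1_{B_i}(x_{t_i})$, with $B_i\in\mathcal Q_{n'}$ and $n'=2^{-L}n$. If $L=L(K)$ and $n$ are large, there are at most $e^{cn/2}$ choices of $p$, $q$ and such a weight.

By Proposition 5.1 and the Borel–Cantelli lemma, almost surely on $G$, all of them eventually satisfy $\|\mathcal D_\Phi\|\le e^{-cn}$. By linearity,
$$\|\mathcal D_\Phi\|\le e^{-cn/2}\tag{6.6}$$
for products of at most $K$ factors $\varphi_i(x_{t_i})$ with $\varphi_i\in H_{n'}$, $|\varphi_i|\le1$ and $t_i\notin[p,p+n/4]$. We assume this for every $K$.

Let $\varphi_1,\dots,\varphi_K$ be real functions bounded by one in both $L^\infty$ and $\mathcal L$. Let $t_1\le\dots\le t_K$, with largest gap $g=t_{i+1}-t_i$. Put
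$$\Phi^-=\prod_{\nu\le i}\varphi_\nu\circ f^{t_\nu},\qquad\Phi^+=\prod_{\nu>i}\varphi_\nu\circ f^{t_\nu}.$$
We claim that, for some $c_2>0$,
$$|\langle(I-\Pi)\Phi^-,\Phi^+\rangle|\le Ce^{-c_2g}.\tag{6.7}$$

We may assume that $g$ is large. Choose a power of two $n\in[\epsilon g,2\epsilon g)$, with $\epsilon>0$ a small constant. Replacing each $\varphi_\nu$ by $E_{n'}\varphi_\nu$ causes an exponentially small error. Now put $u=U^{t_i+n}\Phi^-$ and $u'=U^{t_{i+1}-n}\Phi^+$, so that
$$\langle\Phi^-,\Phi^+\rangle=\langle U^{g-2n}u,u'\rangle.$$

Apply (6.6) on $[t_1,t_K]$, with constant endpoint functions and the jump at time $t_i+n$. This replaces $u$ by $E_nu$. Apply it again on $[t_i+n,t_K]$, with initial function $E_nu$ and the jump at time $t_{i+1}-n$. This replaces $u'$ by $E_nu'$.

Both projected functions have $\mathcal L$-norm at most $2e^{\gamma n}$. By (6.5),
$$\langle U^{g-2n}E_nu,E_nu'\rangle=\langle U^{g-2n}\Pi E_nu,\Pi E_nu'\rangle+O\big(e^{2\gamma n-c_1(g-2n)}\big).$$
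Lemma 6.1 gives $\|\Pi E_n-\Pi\|\le Ce^{-\gamma n}$. For small $\epsilon$, this proves (6.7).

Finally, take the times to be multiples of the period $r$ of $A$, and multiply the first observable by $1_A$. By (6.7) and induction on $K$, Lipschitz functions satisfy
$$\Big|\int\prod_{\nu=1}^K\varphi_\nu\circ f^{t_\nu}\,dm_A-\prod_{\nu=1}^K\int\varphi_\nu\,dm_A\Big|\le C_Ke^{-c_K\min_\nu(t_{\nu+1}-t_\nu)}\prod_{\nu=1}^K\|\varphi_\nu\|_{\rm Lip}.$$
This is exponential mixing of all orders. By the theorem of Björklund and Gorodnik [BG], these inequalities for all $K$ imply the central limit theorem for every Lipschitz observable of $(f^r,m_A)$. ∎
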